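# Localization at large disorder for arbitrary local functions of independent random variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operators $H_\omega=-\Delta+\lambda V_\omega$ on $\ell^2(\mathbb Z^d)$, $d\ge1$, with
$$V_\omega(x)=F\bigl((\omega_{x+j})_{|j|_\infty\le R}\bigr).$$
The $\omega_j$ are independent and identically distributed, and $F$ is any bounded measurable function. Suppose that the law of $V_\omega(0)$ has no atoms, or only atoms of mass at most $(2R+1)^{-C(d)}$. We prove that $H_\omega$ then exhibits exponential and dynamical localization on its whole spectrum for all large $\lambda$. Nothing is assumed about monotonicity or continuity of $F$, or about densities and conditional distributions. The theorem applies to discrete alloy-type models in which the single-site potential changes sign and the coupling constants are singular, including models with Bernoulli couplings. The main step shows that a sign-indefinite change of the potential acts on a decaying solution almost like a rank one perturbation, if it is made at a suitable place.

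## 1 Introduction

Does strong disorder localize all states of a lattice Schrödinger operator, however the potential is built from the random parameters? We show that it does for every bounded, translation covariant, finite range function of i.i.d. variables whose one-site law has no heavy atoms. Section 1.1 describes the difficulty. Section 1.2 reviews earlier results and explains our approach.

### 1.1 Random operators and localization

An operator on $\ell^2(\mathbb Z^d)$ exhibits *exponential localization* in a set of energies if its spectrum there is pure point and the eigenfunctions decay exponentially. *Dynamical localization* means that wave packets with such energies do not spread.

Multiscale analysis [FS83, vDK89] and the fractional moment method [AM93] both have to exclude resonances. Classically this is done by averaging over a random parameter, which uses two properties: the operator is *monotone* in the parameter, and the parameter has a *regular* conditional distribution.

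Tautenhahn's thesis [Tau12] asks whether monotonicity can be given up. Its test case is the discrete alloy-type potential
$$V_\omega(x)=\sum_j\omega_j\,u(x-j) \tag{1.1}$$
with sign-changing $u$. The thesis proves localization at large disorder if the $\omega_j$ have a bounded density and $u$ has finite support and is positive on the boundary of that support. It also shows that (1.1) in general violates the conditional regularity assumed in the theory of correlated potentials [vDK91, ASFH01].

### 1.2 Existing methods and outline of the paper

Each of the two properties has been relaxed in the presence of the other.

- *Non-monotone models with regular randomness.* After [ETV10, ETV11], Elgart, Shamis and Sodin [ESS14] treated (1.1) at large disorder for every finitely supported $u$ and Hölder continuous couplings. Krüger [Krü12], building on [Bou09], allowed analytic dependence on parameters with a bounded density, and exponentially decaying correlations. See also [LPTV15].
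- *Monotone models with singular randomness.* Localization near the spectral edge was proved in [Bou04, BK05, GK13] and, for the lattice Anderson–Bernoulli model, in [DS20, LZ22, LLZ26]. At large disorder, [CKM87] covers independent Hölder continuous potentials, and [Li22] covers the two-dimensional Bernoulli model away from exceptional energies. Imbrie [Imb21] obtained localization at all energies for independent potentials that are uniformly distributed on a large finite set.
- *One dimension.* Transfer matrices handle much more general potentials, see [CKM87, ADZ24].

For $d\ge2$ we know of no earlier result on localization of the whole spectrum that dispenses with both properties. In the continuum, sign-changing single-site potentials with singular couplings are named as an open problem in the introduction of [GK13].

The obstacle is cancellation. A change $W$ of the potential affects a resonance through a sum $\sum_xW(x)\psi(x)\psi'(x)$, where $\psi$ and $\psi'$ are solutions before and after the change. If $W$ changes sign, this sum may vanish, and there is no continuous parameter over which to average.

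We multiply $\psi$ by $\lambda^{h}$, where $h$ is a slightly tilted linear function. At large disorder the equation then becomes almost a transport equation along the first axis. We show that $\lambda^h\psi$ has an approximate local maximum, a *ridge point*, far from the resonances of all smaller scales. If $W$ is placed just ahead of this point, a single term dominates the sum.

Several ideas come from earlier work. The induction on scales is that of [FS83], with resonances controlled during the induction as in [BK05]. Imbrie [Imb21] removes resonances one at a time by fresh randomness at an influential site, which he finds by one-step continuation of solutions (the cone property of [LZ22]). Related rank reduction arguments are used for random matrices [CTV06]. The special role of the boundary sites of $\operatorname{supp}u$ appears in [ETV10, ETV11]. The new part is Section 5, together with the quadratic forms of Section 4 on which it rests.

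Section 2 states the results. Section 3 sets up the multiscale analysis. Sections 4 and 5 prove the estimate that replaces the Wegner bound, and Section 6 deduces localization.

## 2 Model, main results and regularity properties

### 2.1 The model

We write $|x|$ for the $\ell^1$-norm on $\mathbb Z^d$, and
$$B_n(x)=\{y:|y-x|\le n\},\qquad \Lambda_n(x)=\{y:|y-x|_\infty\le n\}.$$
The centre is omitted if it is $0$. The $\ell^2$-norm is $\|\cdot\|$, and $(\Delta\psi)(x)=\sum_{|e|=1}\psi(x+e)$.

Let $(X,\nu)$ be any probability space, $\Omega=X^{\mathbb Z^d}$ and $\mathbb P=\nu^{\otimes\mathbb Z^d}$. Let $R\ge1$ be an integer and $F:X^{\Lambda_R}\to\mathbb R$ be bounded and measurable. Set
$$H_\omega=-\Delta+\lambda V_\omega,\qquad V_\omega(x)=F\bigl((\omega_{x+j})_{j\in\Lambda_R}\bigr).$$
Such fields are called block factors. We put
$$N=2R+1,\qquad p_*=\max_{a\in\mathbb R}\mathbb P(V_\omega(0)=a),\qquad\theta=1-p_*.$$
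The constant $K$ below depends only on $d$ and is fixed in Section 3.1.

**Assumption A.** $p_*\le N^{-2K}$.

This holds in particular if $V_\omega(0)$ has no atoms.

**Assumption B.** $I$ is a compact interval, and $\mathbb P(V_\omega(0)=a)<(\theta/N)^K$ for every $a\in I$.

### 2.2 Main results

Let $\zeta=(30d)^{-5}$.

**Theorem 2.1 (Exponential and dynamical localization).** *Under Assumption A there is $\lambda_0=\lambda_0(d,R,F,\nu)$ such that the following holds for every $\lambda\ge\lambda_0$.*

*(a) Almost surely $H_\omega$ has pure point spectrum, and each eigenfunction obeys $|\psi(x)|\le C_\psi\lambda^{-|x|/12}$.*

*(b) There is $C<\infty$ such that for all $x,y\in\mathbb Z^d$*
$$\mathbb E\Bigl(\sup_{t\in\mathbb R}\bigl|\langle\delta_x,\mathrm e^{-\mathrm itH_\omega}\delta_y\rangle\bigr|\Bigr)\le C\exp(-|x-y|^\zeta).$$

**Theorem 2.2 (Wegner-type bound).** *Under Assumption A, for every $\lambda\ge\lambda_0$ there is $C<\infty$ such that for all $E\in\mathbb R$ and $\varepsilon\in(0,1)$*
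$$\mathbb E\langle\delta_0,\mathbf 1_{[E-\varepsilon,E+\varepsilon]}(H_\omega)\delta_0\rangle\le C\exp(-|\ln\varepsilon|^\zeta).$$

A non-constant potential has only finitely many atoms of mass at least $(\theta/N)^K$. The next theorem shows that only these matter.

**Theorem 2.3 (Localization away from heavy atoms).** *Under Assumption B, for all sufficiently large $\lambda$, the conclusions of Theorems 2.1 and 2.2 hold in $\lambda I$. That is, (a) holds for the spectrum in $\lambda I$, (b) holds for $\mathrm e^{-\mathrm itH_\omega}\mathbf 1_{\lambda I}(H_\omega)$, and the Wegner-type bound holds for $E\in\lambda I$.*

*Remark 2.4.* Under their respective regularity assumptions, [ESS14] gives exponential decay in (b), and [Krü12] allows infinite range. We do not recover these features. Nor do we treat heavy atoms, such as those of the Anderson–Bernoulli model. Near a heavy atom the large disorder limit is a quantum percolation problem, for which complete localization is not expected in general if $d\ge3$.

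### 2.3 The discrete alloy-type model and its regularity properties

**Corollary 2.5.** *Consider (1.1) with $\emptyset\ne\Theta=\operatorname{supp}u\subset\Lambda_R$. Let $\nu$ have compact support, and let $\nu_*=\max_a\nu(\{a\})$. The conclusions of Theorems 2.1 and 2.2 hold in each of the following cases, whatever the signs of $u$.*

*(i) $\nu_*\le N^{-2K}$, for instance if $\nu$ has no atoms.*

*(ii) $\nu$ is a Bernoulli law, and there is $\Theta'\subset\Theta$ with $\nu_*^{|\Theta'|}\le N^{-2K}$ such that the sums of $u$ over the subsets of $\Theta'$ are pairwise different.*

*(iii) $\nu_*^{|\Theta|}\le N^{-2K}$, and $u$ lies outside a Lebesgue null set in $\mathbb R^\Theta$.*

*Proof.* In case (i), conditioning on all couplings but one gives $p_*\le\nu_*$. In case (ii), conditioning on the couplings outside $-\Theta'$ gives $p_*\le\nu_*^{|\Theta'|}$. In case (iii), atoms of $V_\omega(0)$ arise only from the countably many configurations on $-\Theta$ that consist of atoms of $\nu$. For almost every $u$ these give different values, so $p_*\le\nu_*^{|\Theta|}$. ∎

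For example, (ii) covers Bernoulli couplings with $u(x)=(-2)^{-|x|}\mathbf 1_{\Lambda_R}(x)$ for large $R$. Take $\Theta'=\{0,e_1,\dots,Re_1\}$.

*Remark 2.6.* Suppose that (ii) holds with $\Theta'=\Theta$. Then $V_\omega(x)$ determines all couplings that enter it. Hence $V_\omega(0)$ is a function of the other potential values, and its conditional law is a point mass. Theorem 2.1 thus applies to potentials with no conditional regularity at all.

## 3 Multiscale analysis

This section defines good sites at each scale and reduces the induction to Proposition 3.5.

Assumption B is in force from now on; it implies $\theta>0$. Dividing $F$ and $I$ by a constant $c\ge1$ and multiplying $\lambda$ by $c$, we may suppose that $|F|\le1$ and $I\subset[-1,1]$. In Sections 3 to 5 we fix $E\in I$, and all bounds are uniform in $E$. We write $V=V_\omega$ and let
$$A=A_E=\lambda^{-1}H_\omega-E=V-E-\lambda^{-1}\Delta$$
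act on arbitrary real functions on $\mathbb Z^d$.

### 3.1 Constants and the height function

Define the *height* $h(x)=\sum_{i=1}^dN^{1-i}x_i$, and let $\gamma=N^{1-d}$. We have
$$h(e_1)=1,\qquad |h(e_i)|\le\tfrac13\ \ (i\ge2),\qquad |h(x)|\le\min\{|x|,\tfrac32|x|_\infty\}.$$
By uniqueness of expansions in base $N$, different points of $\Lambda_R$ have heights at least $\gamma$ apart. Set
$$r=13dR,\qquad\kappa=\frac\gamma{10},\qquad\sigma=\frac\kappa{100r^2},\qquad m=1-\sigma,\qquad c_0=\frac\theta{2N^{2d}}.$$
The scales and decay rates are
$$L_0=\lceil N/\theta\rceil^{K_1},\quad L_{k+1}=L_k^{30d},\qquad m_0=1-\sigma/2,\quad m_{k+1}=m_k-3/L_k.$$

We choose $K_1=K_1(d)$ so that $L_0\ge12/\sigma+1/c_0$ and $L_0$ exceeds a large constant depending only on $d$. Then $m_k\ge m$ for all $k$. Next we choose $K=K(d)$ so that
$$5|B_r|\,c_0^{-1}(\theta/N)^K\le L_1^{-3d}. \tag{3.1}$$
Both choices are possible because every quantity involved is bounded by a power of $N/\theta\ge3$, with exponent depending only on $d$.

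Lemma 3.1 below then fixes a number $\delta$. Finally, $\lambda$ is taken large in terms of $d$, $R$ and $\delta$. No condition on $\lambda$ will depend on $k$.

### 3.2 Local resampling

To *resample* a coordinate means to replace it by an independent copy.

**Lemma 3.1.** *There are $\delta\in(0,1)$ and $x_0\in\Lambda_R$ with the following properties.*

*(a) $\mathbb P(|V(0)-E|<\delta)\le(\theta/N)^K$ for all $E\in I$.*

*(b) Let $\omega'$ arise from $\omega$ by resampling $\omega_0$, and let $W=V_{\omega'}-V_\omega$. With probability at least $c_0$, we have $|W(x_0)|\ge\delta$ and $h\ge h(x_0)+\gamma$ on $\operatorname{supp}W\setminus\{x_0\}$.*

*Proof.* If (a) failed along $\delta_n\to0$ and $E_n\to E$, then $\mathbb P(V(0)=E)\ge(\theta/N)^K$, contrary to Assumption B. So (a) holds for all small $\delta$.

Two independent copies of $V(0)$ differ with probability at least $\theta$. Pass from one to the other by replacing the $N^d$ coordinates one at a time. Some replacement changes $V(0)$ with probability at least $\theta N^{-d}$. By translation, $\mathbb P(W\ne0)\ge\theta N^{-d}$.

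Since $\operatorname{supp}W\subset\Lambda_R$, some $x_0$ is the lowest point of $\operatorname{supp}W$ with probability at least $2c_0$. This gives (b) for small $\delta$. ∎

For $z\in\mathbb Z^d$ put $z^*=z+7Re_1$. *Resampling at $z$* has two steps.

1. Resample all coordinates of $\omega$ in $\Lambda_{2R}(z^*-x_0)$. Call the result $\omega^1=\omega^{z,1}$.
2. Resample the coordinate $z^*-x_0$ of $\omega^1$ once more. Call the result $\omega^2=\omega^{z,2}$.

Both configurations have law $\mathbb P$. Denote their potentials by $V^1$ and $V^2$. All resampled coordinates, and all sites where the potential changes, lie in
$$\Lambda_{4R}(z^*)\subset B_r(z)\cap\{h\ge h(z)+1\}. \tag{3.2}$$
The resampling is *successful* if the following two conditions hold.

- **(S1)** $|V^i(x)-E|\ge\delta$ for all $x\in B_r(z)$ and $i=1,2$.
- **(S2)** $W=V^2-V^1$ satisfies $|W(z^*)|\ge\delta$, and $h\ge h(z^*)+\gamma$ on $\operatorname{supp}W\setminus\{z^*\}$.

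The function $W$ depends only on the new variables. So (S2) is independent of $\omega$ and has probability at least $c_0$.

### 3.3 Good sites and regular sites

**Definition 3.2.** A site $z$ is *$0$-good* if $|V(z)-E|\ge\delta$ and, given $\omega$, condition (S1) fails with probability at most $c_0/2$.

For $k\ge0$ we always write
$$\ell=L_k,\qquad L=L_{k+1},\qquad b=\ell^{4d},\qquad w=\ell^{22d}.$$
A site $x$ is *$(k+1)$-good* if

- **(G1)** $B_{L^2}(x)$ contains at most $b$ sites that are $k$-bad, and
- **(G2)** $\|\psi\|_\infty\le\lambda^w\|A\psi\|_\infty$ for every $\psi$ supported in $B_L(x)$.

Here *bad* means not good, and $\|A\psi\|_\infty$ is taken over all of $\mathbb Z^d$.

At a $0$-good site, resampling succeeds with conditional probability at least $c_0/2$. By induction, whether $x$ is $k$-good depends only on the coordinates in $B_{2L_k^2}(x)$. Let $p_k$ be the probability that a given site is $k$-bad. Lemma 3.1(a), Markov's inequality and Ineq. (3.1) give $p_0\le L_1^{-3d}$.

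We call $x$ *$(n,M,m')$-regular* if every $\psi:\mathbb Z^d\to\mathbb R$ satisfies
$$|\psi(x)|\le\max_{y\in B_n(x)}\lambda^{-m'|x-y|}\max\bigl\{M|A\psi(y)|,\tfrac12|\psi(y)|\bigr\}.$$
This property depends only on $V$ in $B_n(x)$. It persists if $n$ or $M$ is increased or $m'$ is decreased. Solving the equation at $x$ for $\psi(x)$ shows, for large $\lambda$,
$$|V(x)-E|\ge\delta\quad\Longrightarrow\quad x\text{ is }(1,2/\delta,m_0)\text{-regular}. \tag{3.3}$$

**Lemma 3.3 (Comparison).** *Let $Y$ be finite, and let $g\ge0$ satisfy $g(y)\le\lambda^{m'|x-y|}g(x)$ for all $x,y$. Suppose that each $x\in Y$ is $(n_x,M_x,m')$-regular, and that for all $y\in B_{n_x}(x)$*
$$M_x|A\psi(y)|\le\max\{g(y),\tfrac12|\psi(y)|\},\qquad\text{and}\quad|\psi(y)|\le g(y)\ \text{ if }y\notin Y.$$
*Then $|\psi|\le g$ on $Y$.*

*Proof.* Adding an arbitrarily small constant, we may assume $g>0$. Let $\Gamma=\max\{1,\max_Y|\psi|/g\}$. Regularity gives $|\psi|\le\max\{1,\Gamma/2\}\,g$ on $Y$. Hence $\Gamma=1$. ∎

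**Lemma 3.4.** *Every $k$-good site is $(L_k,\lambda^{L_k},m_k)$-regular.*

*Proof.* The case $k=0$ follows from (3.3). Assume the claim for $k$, let the origin be $(k+1)$-good, and put $m'=m_{k+1}$. By homogeneity it suffices to show $|\psi(0)|\le1$ whenever
$$|A\psi(y)|\le\lambda^{m'|y|-L},\qquad|\psi(y)|\le2\lambda^{m'|y|}\qquad(y\in B_L).$$
Set $\rho=\ell^{23d}$, $n=L/\rho$, $U_i=\max_{B_{i\rho}}|\psi|$ and $s_i=\lambda^{m'(i+1)\rho-L}$. Call $i\in\{0,\dots,n-1\}$ exceptional if $i=0$ or some $k$-bad site $y$ has $\bigl||y|-i\rho\bigr|<\rho$. By (G1) there are at most $3b$ exceptional indices.

For any other $i$, apply Lemma 3.3 with rate $m_k$ and
$$Y=\bigl\{y:\bigl||y|-i\rho\bigr|<\rho-\ell\bigr\},\qquad g(y)=\lambda^{m_k(||y|-i\rho|-\rho+\ell)}U_{i+1}+\lambda^\ell s_i.$$
On the spheres $|y|=i\rho$ and $|y|=i\rho+1$ this gives $|\psi|\le\lambda^{\ell+1}(\lambda^{-m_k\rho}U_{i+1}+s_i)$. Condition (G2) for $\mathbf 1_{B_{i\rho}}\psi$ then yields
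$$U_i\le\lambda^{2w}(\lambda^{-m_k\rho}U_{i+1}+s_i).$$
Put $v_i=\lambda^{-m'i\rho}U_i$. Since $w\le\rho/\ell$, we obtain
$$v_i\le\lambda^{-\rho/\ell}v_{i+1}+\lambda^{2\rho-L}.$$
For exceptional $i$ we use $v_i\le\lambda^\rho v_{i+1}$. As $v_n\le2$ and $3b\le n/2$,
$$|\psi(0)|=v_0\le\lambda^{3b\rho}\bigl(2\lambda^{-L/(2\ell)}+n\lambda^{2\rho-L}\bigr)\le1.\qquad∎$$

The next statement replaces the Wegner estimate. It is proved in Sections 4 and 5.

**Proposition 3.5.** *For every $k\ge0$, the probability that the origin satisfies (G1) but not (G2) is at most $\mathrm e^{-2\ell}$.*

**Proposition 3.6.** *For every $k\ge0$ we have $p_{k+1}\le\mathrm e^{-L_k}$.*

*Proof.* Assume $p_k\le L^{-3d}$, which holds for $k=0$. If (G1) fails, then $B_{L^2}$ contains $\ell$ sites that are $k$-bad and have mutual distances greater than $4\ell^2$. The events that such sites are bad are independent. So (G1) fails with probability at most $(|B_{L^2}|p_k)^\ell\le\mathrm e^{-2\ell}$. Proposition 3.5 gives $p_{k+1}\le\mathrm e^{-\ell}\le L_{k+2}^{-3d}$, which closes the induction. ∎

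## 4 Counting decaying solutions; proof of Proposition 3.5

We expose the potential in order of increasing height and count the approximate solutions that are still decaying. If (G2) fails, this number stays constant and positive over many slabs. Proposition 4.4 says that this is unlikely.

Fix $k$ and put $\mu=\lambda^{-w/2}$. Let $\mathcal H$ be the space of real functions supported in $B_L$. Since $|B_{L+1}|\le\lambda^{\ell/2}$, passing from the maximum norm to the $\ell^2$-norm costs at most a factor $\lambda^{\ell/4}$. For $j\in\mathbb Z$ let
$$t_j=4\ell j,\qquad P_j=\{h\le t_j\},\qquad S_j=\{t_j-\ell<h\le t_j\}.$$
For $\psi\in\mathcal H$ define
$$\alpha_j(\psi)=\|\mathbf 1_{S_j}\psi\|,\qquad\beta_j(\psi)^2=\alpha_j(\psi)^2+\mu^{-2}\|\mathbf 1_{P_j}A\psi\|^2+\mu^2\|\psi\|^2,$$
$$Q_j(\psi)=\alpha_{j-1}(\psi)^2-\beta_j(\psi)^2.$$
The norm $\beta_j$ and the quadratic form $Q_j$ depend only on $V$ in $P_j$. Let $n_j$ be the largest dimension of a subspace of $\mathcal H$ on which $Q_j$ is positive definite.

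We call the slab $(i,j)$ *clear* if all sites of $B_L$ with $t_i<h\le t_j$ are $k$-good. In that case apply Lemmas 3.3 and 3.4 with $Y=B_L\cap\{t_i<h\le t_j-\ell\}$. For $\psi\in\mathcal H$ and $t_i<h(x)\le t_j-\ell$ they give
$$|\psi(x)|\le\lambda^{-m(h(x)-t_i)}\alpha_i(\psi)+\lambda^{-m(t_j-\ell-h(x))}\alpha_j(\psi)+\lambda^\ell\|\mathbf 1_{P_j}A\psi\|. \tag{4.1}$$

**Lemma 4.1.** *(a) Let the slab $(j-1,j+1)$ be clear. If $Q_{j+1}(\psi)\ge0$, then $\beta_j(\psi)\le\lambda^{-\ell}\alpha_{j-1}(\psi)$. In particular $Q_j(\psi)>0$ unless $\psi=0$, and $n_{j+1}\le n_j$.*

*(b) For every $j$, the number $n_j$ is at most the number of $k$-bad sites in $B_L$.*

*Proof.* (a) Ineq. (4.1) on $S_j$ gives $\alpha_j\le\lambda^{-2\ell}(\alpha_{j-1}+\beta_{j+1})$. Since $\beta_{j+1}\le\alpha_j$, we get $\alpha_j\le2\lambda^{-2\ell}\alpha_{j-1}$. Moreover $\beta_j^2\le\alpha_j^2+\beta_{j+1}^2\le2\alpha_j^2$.

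(b) Let $\psi\in\mathcal H$ vanish at all $k$-bad sites. Apply Lemma 3.3 to the $k$-good sites of $B_L\cap\{h\le t_j-\ell\}$. This gives Ineq. (4.1) without its first term. Hence $\alpha_{j-1}\le\lambda^{-2\ell}\beta_j$, and $Q_j(\psi)\le0$. The codimension of the space of such $\psi$ is the number of $k$-bad sites in $B_L$. ∎

**Lemma 4.2 (Cone property with a tilt).** *Let $\phi=\lambda^h\psi$, and suppose $|A\psi(x+e_1)|\le|\psi(x)|/(2\lambda)$.*

*(a) There is $y\in B_2(x)$ with $h(y)\ge h(x)+\frac23$ and $|\phi(y)|\ge|\phi(x)|/5$. In particular $|\psi(y)|\ge\lambda^{-3}|\psi(x)|$.*

*(b) If $|\phi|\le\lambda^{1/3}|\phi(x)|$ on $B_2(x)$, then $|\phi(x+e_1)|\ge|\phi(x)|/5$.*

*Proof.* Put $x'=x+e_1$. Multiplying the definition of $A\psi(x')$ by $\lambda^{h(x')}$ gives
$$\phi(x)=(V(x')-E)\phi(x')-\sum_{|e|=1,\ e\ne-e_1}\lambda^{-1-h(e)}\phi(x'+e)-\lambda^{h(x')}A\psi(x').$$
The last term has modulus at most $|\phi(x)|/2$. In the sum we have $1+h(e)\ge\frac23$. Therefore
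$$|\phi(x)|\le4|\phi(x')|+\lambda^{-1/2}\max_{e\ne-e_1}|\phi(x'+e)|,$$
and both claims follow. ∎

Set $J=\ell^4$ and $n_*=\ell^{11d}$, and define the events
$$T_j=\{\text{the slab }(j,j+J)\text{ is clear and }n_{j+1}=n_{j+J}\ge1\}.$$

**Lemma 4.3.** *Suppose that the origin satisfies (G1) but not (G2). Then for some $j$ with $|j|\le L$, at least $n_*-b$ of the events $T_{j-J},T_{j-2J},\dots,T_{j-n_*J}$ occur.*

*Proof.* Take $\psi\in\mathcal H$ with $\|\psi\|_\infty=1$ and $\|A\psi\|_\infty\le\mu^2$. The numbers
$$f_j=\sup\{|\psi(x)|:h(x)>t_j-\ell\}$$
are non-increasing in $j$. They equal $1$ for very negative $j$ and $0$ for large $j$. If $f_j\ge\mu$, then $6\ell$ applications of Lemma 4.2(a) give $f_{j+1}\ge\lambda^{-18\ell}f_j$.

Call $j$ free if the slab $(j-n_*J,j+2)$ is clear. At most $2bn_*J$ indices are not free. Decreases at these indices alone cannot bring $f_j$ below $\lambda^{-36\ell bn_*J}\ge\mu$. So there is a free $j$ with $f_j\ge\mu$ and $f_{j+1}<f_j$.

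The value $f_j$ is attained at some $x\in B_L$ with $t_j-\ell<h(x)\le t_{j+1}-\ell$. In particular $|j|\le L$. Ineq. (4.1) for the slab $(j-1,j+2)$ gives
$$f_j\le\lambda^{-3m\ell}\bigl(\alpha_{j-1}(\psi)+\lambda^{\ell/4}f_j\bigr)+\lambda^{2\ell}\mu^2.$$
Hence $\alpha_{j-1}(\psi)\ge\lambda^{2\ell}f_j$. On the other hand,
$$\beta_j(\psi)\le\lambda^{\ell/4}(f_j+2\mu)\le3\lambda^{\ell/4}f_j.$$
Thus $Q_j(\psi)>0$. By Lemma 4.1,
$$b\ge n_{j-n_*J+1}\ge\dots\ge n_j\ge1.$$
Fewer than $b$ of the inequalities between consecutive $n_i$ are strict, and the claim follows. ∎

Let $\mathcal F_j$ be generated by the coordinates $\omega_x$ with $h(x)\le t_j+2\ell^2$. Then $T_j\in\mathcal F_{j+J}$.

**Proposition 4.4.** *For every $j$, almost surely $\mathbb P(T_j\mid\mathcal F_j)\le\exp(-\ell^{-6d})$.*

*Proof of Proposition 3.5.* Fix $j$ and $n_*-b$ of the events in Lemma 4.3. By successive conditioning, they all occur with probability at most $\exp(-(n_*-b)\ell^{-6d})$. Summing over all choices gives the bound
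$$(2L+1)\,n_*^{\,b}\exp(-\ell^{5d}/2)\le\mathrm e^{-2\ell}.\qquad∎$$

## 5 Resampling at a ridge point; proof of Proposition 4.4

We show that every configuration in $T_j$ can be moved out of $T_j$ by a local resampling, at a place known in advance up to distance $5J$.

Subtracting $t_j$ from $h$ and relabelling the layers, we may assume $j=0$. Fix the coordinates that generate $\mathcal F_0$. In this section all configurations share these coordinates, and $\mathbb P$ is the conditional law. The potential on $P_2$ is now fixed, and so are $Q_1$ and $Q_2$. Write $T=T_0$. We may assume that $T$ is not empty.

### 5.1 Matching of decaying solutions

For $\omega\in T$, call $\psi\in\mathcal H$ *decaying* if $Q_J(\psi)\ge0$. Iterating Lemma 4.1(a) gives
$$\beta_1(\psi)\le\lambda^{-\ell}\alpha_0(\psi),\qquad\beta_J(\psi)\le\lambda^{-(J-1)\ell}\alpha_0(\psi). \tag{5.1}$$

**Lemma 5.1.** *Let $\omega\in T$, and let $\tilde\psi\in\mathcal H$ satisfy $\beta_1(\tilde\psi)\le\lambda^{-\ell}\alpha_0(\tilde\psi)$. Then there is a function $\psi$, decaying for $\omega$, with*
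$$Q_1(\psi-\tilde\psi)\le0,\qquad\alpha_0(\psi)\le2\alpha_0(\tilde\psi),\qquad\alpha_0(\psi-\tilde\psi)\le3\lambda^{-\ell}\alpha_0(\tilde\psi).$$

We say that $\psi$ is *matched* to $\tilde\psi$.

*Proof.* Let $U$ be a subspace of dimension $n_J$ on which $Q_J$ is positive definite. By Lemma 4.1(a), $Q_1$ is positive definite on $U$. Since $\dim U=n_1$, we have $Q_1\le0$ on the $Q_1$-orthogonal complement of $U$.

Let $\psi$ be the $Q_1$-orthogonal projection of $\tilde\psi$ onto $U$. Then $Q_1(\psi-\tilde\psi)\le0$, so
$$\alpha_0(\psi-\tilde\psi)\le\beta_1(\psi)+\beta_1(\tilde\psi)\le\lambda^{-\ell}\bigl(\alpha_0(\psi)+\alpha_0(\tilde\psi)\bigr).$$
The other two bounds follow. ∎

Since $T\ne\emptyset$, we have $n_2\ge1$. By Lemma 4.1(a) we can fix $\psi_{\rm ref}\in\mathcal H$ and $y_0\in S_0$ with
$$\alpha_0(\psi_{\rm ref})=1,\qquad\beta_1(\psi_{\rm ref})\le\lambda^{-\ell},\qquad|\psi_{\rm ref}(y_0)|\ge\lambda^{-\ell/4}.$$
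The same $\psi_{\rm ref}$ and $y_0$ serve for all $\omega\in T$.

Every decaying function below arises from $\psi_{\rm ref}$ by at most three matchings, so it has $\alpha_0\le8$. Put $\eta=\lambda^{-20J}$. By Ineq. (5.1), each such function satisfies, for its own configuration,
$$\beta_J(\psi)\le\eta,\quad\text{hence}\quad\alpha_J(\psi)\le\eta,\quad\|\mathbf 1_{P_J}A\psi\|\le\mu\eta,\quad\|\psi\|\le\eta/\mu. \tag{5.2}$$

### 5.2 Existence of a ridge point

Let $\phi=\lambda^h\psi$. We call $z$ a *ridge point* if $|\phi|\le\lambda^\kappa|\phi(z)|$ on $B_r(z)$. We call $z$ *clean* if, for every $0\le i<k$, the ball $B_{2L_{i+1}}(z)$ contains no $i$-bad site.

**Lemma 5.2.** *Let $\omega\in T$, and let $\psi$ be matched to $\psi_{\rm ref}$. There is a clean, $0$-good ridge point $z\in B_{5J}(y_0)$ with*
$$J/2\le h(z)\le2J,\qquad|\psi(z)|\ge\lambda^{-3J}.$$

*Proof.* Inequalities (4.1) and (5.2) give $|\psi|\le2\lambda^{-mh}+2\eta$ on $\{0<h\le t_J-\ell\}$. Hence
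$$|\phi|\le3\lambda^{2\sigma J}\quad\text{on }\{0<h\le2J\}. \tag{5.3}$$
By Lemma 5.1, $|\psi(y_0)|\ge\lambda^{-\ell}$, and so $|\phi(y_0)|\ge\lambda^{-2\ell}$.

*A path.* Starting at $y_0$, apply Lemma 4.2(a) until the height is at least $J$. This takes at most $2J$ steps. It ends at some $z_0\in B_{4J}(y_0)$ with $J\le h(z_0)\le J+2$.

Now make $n=\lfloor J/(2r)\rfloor$ further steps.

- If $z_t$ is a ridge point, put $z_{t+1}=z_t+e_1$. By Lemma 4.2(b), $|\phi|$ decreases at most by a factor $5$.
- Otherwise *jump* to some $z_{t+1}\in B_r(z_t)$ with $|\phi(z_{t+1})|>\lambda^\kappa|\phi(z_t)|$.

All $z_t$ lie in $B_{5J}(y_0)$ and have height in $[J/2,2J]$. Along the whole path we have, inductively,
$$|\phi|\ge5^{-3J}\lambda^{-2\ell}\ge3\lambda^{-\sigma J},\qquad|\psi|\ge\lambda^{-3J}.$$
Together with Ineq. (5.2), this justifies each use of Lemma 4.2. It also shows that the path stays in $B_L$.

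*There are few jumps.* Let $q$ be the number of jumps. Then $|\phi(z_n)|\ge3\lambda^{\kappa q-\sigma J}$. By Ineq. (5.3),
$$q\le\frac{3\sigma J}\kappa=\frac{3J}{100r^2},\qquad\text{so}\qquad(2r+1)q\le\frac n2.$$
From $z_0$ to $z_n$ the first coordinate increases by at least $n-q-rq$. The jumps cross at most $rq$ of the unit intervals in between, and the remaining ones are crossed by steps from ridge points. So there is a set $\mathcal S$ of at least $n/2$ times $t<n$ for which the $z_t$ are ridge points with pairwise different first coordinates.

*One of these points is clean.* If $z_t$ is not clean, let the *type* of $t$ be the largest $i<k$ such that $B_{2L_{i+1}}(z_t)$ contains an $i$-bad site. Then $z_t$ is $(i+1)$-good. This follows from maximality if $i+1<k$, and from the clear slab if $i+1=k$.

Fix $i<k$. Divide the times into at most $6rn/L_{i+1}^2$ blocks, each with at most $L_{i+1}^2/(2r)$ consecutive times. Suppose that a block contains a time $t$ of type $i$. Every $i$-bad site within distance $2L_{i+1}$ of this piece of the path lies in $B_{L_{i+1}^2}(z_t)$. By (G1) there are at most $L_i^{4d}$ such sites. Each is within distance $2L_{i+1}$ of at most $5L_{i+1}$ points $z_{t'}$ with $t'\in\mathcal S$, because their first coordinates differ.

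So the number of times in $\mathcal S$ of type $i$ is at most
$$30rnL_i^{4d}/L_{i+1}\le n/L_i.$$
Since $\sum_i1/L_i<1/2$, some $t\in\mathcal S$ gives a clean point $z=z_t$. It is $0$-good because it is clean if $k\ge1$, and because the slab is clear if $k=0$. ∎

### 5.3 The response to a resampling

Let $\omega$, $\psi$ and $z$ be as in Lemma 5.2, and resample at $z$. By (3.2) the fixed coordinates are not touched. In this subsection and the next we suppose, aiming at a contradiction, that
$$\text{the resampling is successful and }\ \omega^1,\omega^2\in T. \tag{5.4}$$
Write $V^0=V$ and $\psi^0=\psi$, and let $A^i$ be the operator with potential $V^i$. For $i=1,2$ let $\psi^i$ be decaying for $\omega^i$ and matched to $\psi^{i-1}$.

**Lemma 5.3.** *Let $i\in\{1,2\}$, $\chi=\psi^i-\psi^{i-1}$ and $f=(V^i-V^{i-1})\psi^{i-1}$. Then for all $x\in B_r(z)$*
$$|\chi(x)|\le\frac3\delta\max_y\lambda^{-m|x-y|}|f(y)|+\lambda^{-10J}.$$

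*Proof.* We have $A^i\chi+f=A^i\psi^i-A^{i-1}\psi^{i-1}$. So $|A^i\chi+f|\le2\mu\eta$ on $P_J$.

Let $x\in Y=B_L\cap\{0<h\le t_J-\ell\}$. Let $j$ be the smallest index in $\{0,\dots,k-1\}$ with $|x-z|\le2L_{j+1}$, and put $j=k$ if there is none. Since $z$ is clean and the slab is clear, $x$ is $j$-good for $\omega$.

- If $j=0$, then $|V^i(x)-E|\ge\delta$. This follows from (S1) inside $B_r(z)$ and from $V^i=V$ outside. So $x$ is $(1,2/\delta,m)$-regular for $A^i$.
- If $j\ge1$, then $|x-z|>2L_j$, so $B_{L_j}(x)$ does not meet $B_r(z)$. Hence $x$ is $(L_j,\lambda^\ell,m)$-regular for $A^i$, and $f=0$ on $B_{L_j}(x)$.

Lemma 3.3 therefore gives, on $\{0<h\le t_J-\ell\}$,
$$|\chi(x)|\le\frac2\delta\max_y\lambda^{-m|x-y|}|f(y)|+\lambda^{-mh(x)}\alpha_0(\chi)+2\eta. \tag{5.5}$$
The layer $S_1$ has distance at least $J/2-4\ell$ from $\operatorname{supp}f$. So Ineq. (5.5) implies
$$\alpha_1(\chi)\le\tfrac12\|f\|_\infty+\tfrac12\alpha_0(\chi)+2\lambda^{\ell/4}\eta.$$
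Matching gives $Q_1(\chi)\le0$, and $V^i=V^{i-1}$ on $P_1$. With Ineq. (5.2) this yields
$$\alpha_0(\chi)\le\beta_1(\chi)\le\alpha_1(\chi)+2\eta.$$
The last two displays give $\alpha_0(\chi)\le\|f\|_\infty+\lambda^\ell\eta$. Insert this into Ineq. (5.5), and note that $h(x)\ge2r\ge|x-y|$ for $x\in B_r(z)$ and $y\in\operatorname{supp}f$. ∎

### 5.4 One site dominates

Let $W=V^2-V^1$. We estimate $\sum W\psi^1\psi^2$ from above and from below.

*Upper bound.* Let $P=\{h\le t_J-1\}$, which contains $\operatorname{supp}W$. Then
$$\sum W\psi^1\psi^2=\sum_P(\psi^1A^2\psi^2-\psi^2A^1\psi^1)+\lambda^{-1}\sum_P(\psi^1\Delta\psi^2-\psi^2\Delta\psi^1).$$
By Ineq. (5.2) the first sum has modulus at most $2\eta^2$. In the second sum only the bonds leaving $P$ contribute, and both ends of such a bond lie in $S_J$. Hence
$$\Bigl|\sum W\psi^1\psi^2\Bigr|\le2\eta^2+4d\lambda^{-1}\eta^2\le3\eta^2. \tag{5.6}$$

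*The ridge survives the first resampling.* Put $\Phi=|\phi(z)|$ and $\phi^1=\lambda^h\psi^1$. For $x,y\in B_r(z)$ we have
$$\lambda^{h(x)-m|x-y|}|\psi(y)|\le\lambda^{\sigma|x-y|}|\phi(y)|\le\lambda^{2r\sigma+\kappa}\Phi.$$
Since $2r\sigma\le\kappa/2$ and $|\psi(z)|\ge\lambda^{-3J}$, Lemma 5.3 with $i=1$ gives
$$|\phi^1|\le\lambda^{2\kappa}\Phi\quad\text{on }B_r(z). \tag{5.7}$$
By (3.2) and the ridge property, $|\psi|\le\lambda^{\kappa-1}|\psi(z)|$ wherever $V^1\ne V$. So Lemma 5.3 also gives
$$|\psi^1(z)-\psi(z)|\le7\delta^{-1}\lambda^{\kappa-1}|\psi(z)|,$$
and therefore $|\phi^1(z)|\ge\Phi/2$.

Now apply Lemma 4.2(b) to $\psi^1$ and $A^1$ along the segment from $z$ to $z^*$. At each point $x$ of the segment we obtain, inductively,
$$|\phi^1(x)|\ge5^{-7R}\Phi/2\ge\lambda^{-\kappa}\Phi,\qquad|\psi^1(x)|\ge\lambda^{-4J}.$$
The hypotheses of that lemma follow from Ineq. (5.2), Ineq. (5.7) and $3\kappa\le1/3$.

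Set $s=|\psi^1(z^*)|\ge\lambda^{-4J}$. By (S2) and Ineq. (5.7),
$$|\psi^1|\le\lambda^{3\kappa-\gamma}s\le\lambda^{-\gamma/2}s\quad\text{on }\operatorname{supp}W\setminus\{z^*\}. \tag{5.8}$$

*Lower bound.* By Ineq. (5.8), $\|W\psi^1\|_\infty\le2s$. Lemma 5.3 with $i=2$ gives $|\psi^2-\psi^1|\le7s/\delta$ on $B_r(z)$. In particular $|\psi^2|\le8s/\delta$ on $\operatorname{supp}W$. Consider the identity
$$(V^2-E)\psi^2-(V^1-E)\psi^1=\lambda^{-1}\Delta(\psi^2-\psi^1)+A^2\psi^2-A^1\psi^1.$$
At $z^*$ its right side has modulus at most $14ds/(\delta\lambda)+2\eta\le\delta s/2$. By (S1) it follows that $|\psi^2(z^*)|\ge\delta s/4$.

The support of $W$ has at most $N^d$ points. So (S2) and Ineq. (5.8) give
$$\Bigl|\sum W\psi^1\psi^2\Bigr|\ge\frac{\delta^2s^2}4-\frac{16N^d}\delta\lambda^{-\gamma/2}s^2\ge\frac{\delta^2s^2}8\ge\lambda^{-9J}.$$
This contradicts Ineq. (5.6). Hence (5.4) is impossible.

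*Proof of Proposition 4.4.* Let $Z=B_{5J}(y_0)\cap\{h\ge J/2\}$. This set is the same for all $\omega\in T$, and $|Z|\le(11J)^d$.

We have shown that for each $\omega\in T$ there is a $0$-good $z\in Z$ at which every successful resampling puts $\omega^{z,1}$ or $\omega^{z,2}$ outside $T$. Thus
$$\sum_{z\in Z}\sum_{i=1}^2\mathbb P(\omega^{z,i}\notin T\mid\omega)\ge\frac{c_0}2\qquad(\omega\in T).$$
Each $\omega^{z,i}$ has the same conditional law as $\omega$. Integration gives $2|Z|(1-\mathbb P(T))\ge c_0\mathbb P(T)/2$. Therefore
$$\mathbb P(T)\le\Bigl(1+\frac{c_0}{4|Z|}\Bigr)^{-1}\le\exp(-\ell^{-6d}).\qquad∎$$

## 6 Exponential and dynamical localization; proof of Theorems 2.1, 2.2 and 2.3

It remains to pass from a fixed energy to all energies. We adapt an argument of [ETV10] and [Tau12, Section 3.5]; see also [Chu14]. The final steps follow [vDK89] and [GK01]. Here $\lambda$ is fixed, and the meaning of "large" may depend on it.

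Suppose that all sites of $B_n(x)$ are $k$-good at energy $E$, and that $\lambda^{L_k}|A_E\psi|\le\max\{c,|\psi|/2\}$ on $B_{n+L_k}(x)$ for some $c\ge0$. Lemma 3.3 with $g(y)=c+\lambda^{m(|y-x|-n)}\max_{B_{n+L_k}(x)}|\psi|$ gives
$$|\psi(x)|\le c+\lambda^{-mn}\max_{B_{n+L_k}(x)}|\psi|. \tag{6.1}$$

**Proposition 6.1.** *Let $D=|x-y|$ be large. With probability at least $1-\exp(-D^\zeta)$, for every $E\in I$ and every solution of $A_E\psi=0$ on $\mathbb Z^d$ there is $v\in\{x,y\}$ with*
$$|\psi(v)|\le\lambda^{-D/11}\max_{B_D(v)}|\psi|. \tag{6.2}$$

*Proof.* Let $n=\lfloor D/5\rfloor$, and choose $k$ with $L_k^3\le n<L_{k+1}^3$. Let $B=B_{2n}(x)$. Let $H_B$ be the restriction of $\lambda^{-1}H_\omega$ to $B$, and $G(E;\cdot,\cdot)$ its Green function.

Let $\Sigma$ be the set of $E\in I$ that are eigenvalues of $H_B$ or satisfy $|G(E;x,v)|>\lambda^{-n/2}$ for some $v$ with $|v-x|=2n$. Each $G(\cdot\,;x,v)$ is rational of degree at most $|B|$ and vanishes at infinity. So $\Sigma$ is a union of at most $5|B|^2$ intervals, some of which may be points.

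Suppose that all sites of $B_n(x)$ are $k$-good at $E$, and that $E$ has distance at least $\mathrm e^{-n}$ from the spectrum of $H_B$. Ineq. (6.1), applied to $G(E;\cdot,v)$, gives $|G(E;x,v)|\le\lambda^{-mn}\mathrm e^n$. Thus $E\notin\Sigma$. By Proposition 3.6 and Fubini's theorem, the Lebesgue measure of $\Sigma$ satisfies
$$\mathbb E|\Sigma|\le2|B|\bigl(\mathrm e^{-n}+\mathrm e^{-L_{k-1}}\bigr).$$
Let $\tau=\lambda^{-L_{k-2}}/2$. By Markov's inequality, $\mathbb P(|\Sigma|>\tau)\le\mathrm e^{-L_{k-2}}$ for large $D$.

Divide $I$ into the cells $I\cap[j\tau,(j+1)\tau)$, and choose an energy $E_j$ in each non-empty cell. If $|\Sigma|\le\tau$, then $\Sigma$ meets at most $10|B|^2$ cells. The set $\Sigma$ and the $(k-2)$-goodness of the sites of $B_n(y)$ depend on disjoint sets of coordinates. Hence, outside a further event of probability at most $10|B|^3\mathrm e^{-L_{k-3}}$, all sites of $B_n(y)$ are $(k-2)$-good at every $E_j$ whose cell meets $\Sigma$.

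Since $L_{k-3}\ge n^{1/(3(30d)^4)}$, the two excluded events have total probability at most $\exp(-D^\zeta)$. Suppose that neither occurs, and let $A_E\psi=0$.

If $E\notin\Sigma$, the Green function on $B$ gives
$$|\psi(x)|\le|B|\lambda^{-n/2}\max_{B_{2n+1}(x)}|\psi|.$$
If $E\in\Sigma$, let $E_j$ be the chosen energy of its cell. Then $\lambda^{L_{k-2}}|A_{E_j}\psi|\le|\psi|/2$, and Ineq. (6.1) gives
$$|\psi(y)|\le\lambda^{-mn}\max_{B_{2n}(y)}|\psi|.$$
Either bound implies Ineq. (6.2). ∎

*Proof of Theorem 2.3.* We prove the three conclusions in turn.

*Exponential localization.* By the Borel–Cantelli lemma, almost surely the event of Proposition 6.1 occurs for each $x$ and all but finitely many $y$. Let $\psi$ be a non-zero, polynomially bounded solution of $A_E\psi=0$ with $E\in I$. Passing to real and imaginary parts, we may assume that $\psi$ is real.

Choose $x$ with $\psi(x)\ne0$. For large $|x-y|$, Ineq. (6.2) fails at $v=x$, so it holds at $v=y$. Hence $|\psi(y)|\le C_\psi\lambda^{-|y|/12}$.

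Almost every energy, with respect to a spectral measure of $H_\omega$, admits a non-zero polynomially bounded solution; see [Kir08, Section 7]. In $\lambda I$ all these energies are eigenvalues. So the spectrum there is pure point.

*Dynamical localization.* Let $(\psi_i)$ be a real orthonormal eigenbasis of the range of $\mathbf 1_{\lambda I}(H_\omega)$. For all $t$,
$$\bigl|\langle\delta_x,\mathrm e^{-\mathrm itH_\omega}\mathbf 1_{\lambda I}(H_\omega)\delta_y\rangle\bigr|\le\sum_i|\psi_i(x)\psi_i(y)|.$$
By the inequalities of Cauchy–Schwarz and Bessel, such a sum is at most $1$ for any two sites. On the event of Proposition 6.1, insert Ineq. (6.2) and bound each maximum by a sum. The right side is then at most $2|B_D|\lambda^{-D/11}$. Taking expectations gives (b).

*Wegner-type bound.* It suffices to consider small $\varepsilon$. Choose $k\ge1$ with $\lambda^{-2L_{k+1}}<\varepsilon\le\lambda^{-2L_k}$. For $E\in I$ let
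$$\psi=\mathbf 1_{[\lambda E-\varepsilon,\lambda E+\varepsilon]}(H_\omega)\delta_0.$$
Then $\|\psi\|\le1$ and $\|A_E\psi\|\le\varepsilon$. Ineq. (6.1) with $n=L_k$ and $c=\lambda^{-L_k}$, together with Proposition 3.6, gives
$$\mathbb E\,\psi(0)\le2\lambda^{-mL_k}+|B_{L_k}|\,\mathrm e^{-L_{k-1}}.$$
Since $L_{k-1}\ge\bigl(|\ln\varepsilon|/(2\ln\lambda)\bigr)^{1/(30d)^2}$, the bound follows. ∎

*Proof of Theorems 2.1 and 2.2.* Assumption A gives $\theta>1/N$, so Assumption B holds for every compact interval. Apply Theorem 2.3 with $I=[-\|F\|_\infty-1,\|F\|_\infty+1]$. For $\lambda\ge2d+1$, the interval $\lambda I$ contains all energies within distance $1$ of the spectrum. ∎
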